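# The Tardos–Kaiser bound for d-intervals is asymptotically tight within a factor of two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tardos and Kaiser proved that families of $d$-intervals satisfy $\tau\le(d^2-d+1)\nu$, and that families of separated $d$-intervals satisfy $\tau\le(d^2-d)\nu$. Matoušek's lower bounds from 2001 fall short by factors of order $\log d$ and $\log^2 d$. We construct pairwise intersecting families with $\tau\ge(2/3-o(1))d^2$ in the first setting and $\tau\ge(1/2-o(1))d^2$ in the second. It follows that the colorful, matroidal and multiple-cake versions of the theorem are also optimal within a factor $2+o(1)$. We further determine all Hadwiger–Debrunner numbers of $d$-intervals up to an absolute constant, and disprove two conjectures of Aharoni, Kaiser and Zerbib.

## 1. Introduction

A *$d$-interval* is a nonempty union of at most $d$ compact intervals on a line. A *separated $d$-interval* is a nonempty union of compact intervals, at most one on each of $d$ fixed disjoint lines. All families in this paper are finite. We write $\tau$ for the least number of points meeting all members of a family, and $\nu$ for the largest number of pairwise disjoint members.

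Tardos [Ta] and Kaiser [Ka] proved by topological methods that, for $d\ge2$,
$$\tau\le(d^2-d+1)\nu\ \text{ for $d$-intervals},\qquad \tau\le(d^2-d)\nu\ \text{ for separated $d$-intervals}.$$
This is the model application of the KKM method [AKZ, MZ]. It has a colorful version due to Frick and Zerbib [FZ] and a matroid version due to McGinnis [Mc], with the same quadratic factors. We show that these factors are nearly the right ones.

Let $f(d)$ be the maximum of $\tau$ over pairwise intersecting families of $d$-intervals, and let $s(d)$ be the same maximum for separated $d$-intervals. Taking disjoint copies gives families with $\tau=f(d)\nu$, or $\tau=s(d)\nu$, for every value of $\nu$.

**Previous bounds.** Building on set-pair systems of Sgall [Sg], Matoušek [Ma] proved
$$f(d)=\Omega(d^2/\log d),\qquad s(d)=\Omega(d^2/\log^2d).$$
His bounds are still quoted as the best known in [MZ, KS]. Pabbaraju [Pa] recently constructed set-pair systems without logarithmic loss for a problem in query complexity. These may well give $f(d)=\Omega(d^2)$ through Matoušek's reduction, but I know of no such consequence for $s(d)$. Our constructions do not use set pairs.

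**Theorem 1.** For every $d\ge1$,
$$f(d)\ge\binom{d+1}{2},\qquad s(d)\ge \frac{d^2}{12}.$$
Moreover, as $d\to\infty$,
$$f(d)\ge\left(\tfrac23-o(1)\right)d^2,\qquad s(d)\ge\left(\tfrac12-o(1)\right)d^2.$$

Thus the largest possible ratio $\tau/\nu$ is $\Theta(d^2)$ in both settings. The two Tardos–Kaiser bounds, and hence their generalizations in [FZ, Mc], cannot be improved by more than factors $3/2+o(1)$ and $2+o(1)$ respectively. We do not determine the exact leading constants.

**Fair division.** Suppose $d$ cakes are each cut into $r$ intervals, and each player wants one piece of every cake. Given $d(r-1)+1$ hungry players with closed preferences, there is a division in which at least $r/(d-1)$ players prefer pairwise disjoint tuples of pieces. See [NSZ], and [Mc] for the matroid version. This is also nearly optimal.

**Corollary 2.** For all $d$ and $r$ there is a closed, hungry preference with the following property. However many players share this preference, in any division at most $\lceil dr/s(d)\rceil\le\lceil(2+o(1))r/d\rceil$ of them can receive pairwise disjoint preferred tuples. Here $o(1)\to0$ as $d\to\infty$.

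**The $(p,q)$-problem.** A family with at least $p$ members has the *$(p,q)$-property* if among any $p$ members some $q$ have a common point. Let $H_d(p,q)$ be the maximum of $\tau$ over such families of $d$-intervals. Zerbib [Ze] proved $H_d(p,q)=O_{p,q}(d^{q/(q-1)})$. Keller and Smorodinsky [KS] improved this to $O(p\,d^{q/(q-1)})$ and obtained nearly exact values for large $q$. They note that for fixed $q>2$ no lower bound of comparable order was known.

**Theorem 3.** For all $d\ge1$ and $p\ge q\ge2$, with absolute implied constants,
$$H_d(p,q)=\Theta\!\left(p-q+\frac pq\,d^{q/(q-1)}\right).$$

**Fractional piercing.** Alon [Al] proved that the fractional piercing number of $d$-intervals satisfies $\tau^*\le2d\nu$. Aharoni, Kaiser and Zerbib [AKZ] conjectured that $\tau^*\le d\nu$ in the separated case. They also conjectured that a family of $d$-intervals covering no point more than $\Delta$ times splits into $d\Delta$ matchings.

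**Theorem 4.** For $d\ge3$ and $n\ge1$ there are $(2d-2)n$ pairwise intersecting separated $d$-intervals covering no point more than $n+1$ times.

Such a family has $\tau^*\ge(2d-2)n/(n+1)$ and needs $(2d-2)n$ matchings. So both conjectures fail for every $d\ge3$, and the constant $2$ in Alon's bound is asymptotically sharp.

### Conventions

Our constructions are discrete. A *run* is a set of consecutive integers. In a grid $[m]\times\mathbb Z$, the set $\{t\}\times\mathbb Z$ is *track* $t$. The second coordinate of a point is its *position*, and $\pi$ denotes projection to positions.

Replacing runs by their convex hulls preserves intersections. It also preserves $\tau$, since a piercing point can be rounded down. Tracks can be laid side by side on one line. If a member misses a track, we may give it a private point there without changing $\tau$ or $\nu$.

"Intersecting" means pairwise intersecting. A set is *$X$-free* if it is disjoint from $X$.

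## 2. Explicit constructions

### The bound $f(d)\ge\binom{d+1}2$

The construction is an interval analogue of the triangular intersecting hypergraph of [EL]. Take disjoint runs $R_1,\dots,R_d$ of $d^3$ points each. A member of *type $i$* consists of

- the run $R_i$ with at most $i-1$ points deleted, and
- a run of $d$ points in each $R_j$ with $j>i$.

Such a set has at most $i+(d-i)=d$ runs. Two members of type $i$ meet in $R_i$. Members of types $i<j$ meet in $R_j$, because $d>j-1$.

Let $|X|<\binom{d+1}2$. Then $|X\cap R_i|\le i-1$ for some $i$. Each $R_j$ splits into $d^2>|X|$ runs of $d$ points, and one of these is $X$-free. Hence some member of type $i$ is $X$-free. ∎

### Posts and sweeps

In the separated case we cannot step over a point of $X$ by starting a new run on the same track. We change tracks instead.

Fix an integer $w$. A *segment* is a run $S$ of $w^2$ positions. Let $T$ be a set of tracks.

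- A *post* in $T\times S$ is a set $T\times R$, where $R\subseteq S$ is a run of $w$ positions.
- A *sweep* in $T\times S$ is a subset whose projection misses fewer than $w$ positions of $S$.

Every post in $T\times S$ meets every sweep in $T\times S$. If $|X|<w$, there is an $X$-free post, and any subset whose projection contains $S\setminus\pi(X)$ is a sweep.

The next lemma is a moving-knife argument in the style of [DS]; compare [AHZ].

**Lemma 5.** Let $I$ be a run of positions and $T$ a set of $b\ge1$ tracks. Suppose that either

(a) each track contains fewer than $b$ points of $X\cap(T\times I)$, or

(b) $|X\cap(T\times I)|<\binom{b+1}2$.

Then $T\times I$ has an $X$-free subset, with at most one run per track, whose projection contains $I\setminus\pi(X)$.

*Proof.* We use induction on $b$. If some track is $X$-free over $I$, use that track. This always happens when $b=1$.

Otherwise consider the first point of $X$ over $I$ on each track. Choose a track for which the position $y$ of this point is largest, and use it to cover the positions before $y$. The position $y$ itself lies in $\pi(X)$. Each of the $b$ tracks has a point of $X$ at or before $y$. So the same hypothesis holds for the other $b-1$ tracks and the positions after $y$. ∎

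### The bound $s(d)\ge d^2/12$

We claim that for $a,b\ge1$,
$$s(a+b)\ \ge\ s(a)+\min\left\{s(a),\binom{b+1}2\right\}.\tag{1}$$

On $a$ tracks, place disjoint copies $\mathcal G_1,\mathcal G_2$ of an intersecting separated family with $\tau=s(a)$. On $b$ further tracks take one segment, with $w=2s(a)$. The new family consists of

- all unions of a member of $\mathcal G_1$ with a post, and
- all unions of a member of $\mathcal G_2$ with a sweep having at most one run per track.

This family is intersecting. Suppose $X$ pierces it and $|X|$ is smaller than the right side of (1). There is an $X$-free post, so $X$ pierces $\mathcal G_1$, which takes $s(a)$ points. The remaining points cannot pierce $\mathcal G_2$, and by Lemma 5(b) they miss a permitted sweep. This contradiction proves (1).

For $d\le3$ we have $s(d)\ge1\ge d^2/12$. For $d\ge4$, put $b=\lfloor2d/7\rfloor$ and $a=d-b$. Then $2a^2\ge d^2$. Also $7b+6\ge2d$, so
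$$12\binom{b+1}2=6b(b+1)\ge b(2d-b)=d^2-a^2.$$
Induction and (1) now give $s(d)\ge d^2/12$. ∎

## 3. A rounding lemma

To get better constants we must sweep several segments at once while wasting almost no tracks. The next lemma shows that it is enough to do this fractionally. In Sections 3 and 4 we set $w=2m^2$.

**Lemma 6.** Fix $\varepsilon>0$ and $g$, and let $m$ be sufficiently large. Let $S_j$ $(j\in J)$ be at most $g$ disjoint segments. Let $X\subseteq[m]\times\mathbb Z$ with $|X|<2m^2$, and put $k_{jt}=|X\cap(\{t\}\times S_j)|$. Suppose that numbers $0\le p_{jt}\le1/(\varepsilon m)$ satisfy
$$\sum_t p_{jt}=1\quad\text{for all }j,\qquad \sum_j p_{jt}k_{jt}\le1-\varepsilon\quad\text{for all }t.$$
Then there are $X$-free sweeps in the sets $\{t:p_{jt}>0\}\times S_j$ whose union has at most one run per track.

*Proof.* Implied constants in this proof depend on $\varepsilon$ and $g$.

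Cut each segment from left to right into *chunks*, closing a chunk as soon as at least $m^{5/4}$ points of $X$ lie over it. There are $O(m^{3/4})$ chunks. At most $m$ points lie over any one position, so at most $2m^{5/4}$ points lie over any chunk.

For a chunk $I\subseteq S_j$, put
$$c_{It}=|X\cap(\{t\}\times I)|,\qquad P_I(c)=\sum_{t:\,c_{It}=c}p_{jt}.$$
Then $P_I$ is a probability distribution with mean $O(m^{1/4})$. Call $c$ *admissible* for $I$ if $c\le m^{1/3}$ and $P_I(c)\ge m^{-1/2}$. By Markov's inequality, the admissible values have total mass
$$z_I\ge1-O(m^{-1/12})-(m^{1/3}+1)m^{-1/2}=1-o(1).$$

Independently for each chunk $I$, choose an admissible value $c_I$, taking $c$ with probability $P_I(c)/z_I$. Define
$$\varphi_{It}=\begin{cases}(c_I+1)\,p_{jt}/P_I(c_I)&\text{if }c_{It}=c_I,\\0&\text{otherwise.}\end{cases}$$
Then $\sum_t\varphi_{It}=c_I+1$ and $0\le\varphi_{It}=O(m^{-1/6})$. Moreover $\mathbb E\varphi_{It}\le(c_{It}+1)p_{jt}/z_I$. Hence for each track $t$,
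$$\mathbb E\sum_I\varphi_{It}\le(1+o(1))\Big(\sum_jp_{jt}k_{jt}+O(m^{-1/4})\Big)\le1-\varepsilon/2.$$
By Chernoff's inequality, $\sum_I\varphi_{It}>1$ has probability $\exp(-\Omega(m^{1/6}))$. So we can fix the values $c_I$ such that $\sum_I\varphi_{It}\le1$ for all $m$ tracks.

Join $I$ to $t$ when $\varphi_{It}>0$. Any set $\mathcal C$ of chunks has at least
$$\sum_t\sum_{I\in\mathcal C}\varphi_{It}=\sum_{I\in\mathcal C}(c_I+1)$$
neighbors. By Hall's theorem we can give each chunk $I$ its own $c_I+1$ neighboring tracks, with no track used twice. Each of these tracks has $p_{jt}>0$ and exactly $c_I$ points of $X$ over $I$. Apply Lemma 5(a) to every chunk. ∎

## 4. The main construction

**Proposition 7.** For every $0<\varepsilon<1/100$ there is an integer $g$ such that the following holds for all sufficiently large multiples $m$ of $2^g$. There is an intersecting family $\mathcal K$ of subsets of a finite grid with $m$ *main* tracks and $\lceil\varepsilon m\rceil$ *auxiliary* tracks, each member of which meets every main track. For every $X$ with $|X|=\rho m^2<2m^2$, some $X$-free member of $\mathcal K$

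(i) has at most one run per track, if $\rho\le\frac12-20\varepsilon$;

(ii) has at most $\big(\max\{1,\tfrac12+\rho\}+O(\varepsilon)\big)m$ runs in any case.

The implied constant is absolute.

The members will have types, which are the vertices of a tournament. A member places a post on half of the main tracks and uses the other half to sweep the segments of its out-neighbors. The auxiliary tracks make members of the same type intersect.

*Proof.* Put $\gamma=\varepsilon^5/20$ and $h=\lceil2/\gamma\rceil$. Let $g$ be large in terms of $\varepsilon$.

**Step 1: the tournament.** Given a tournament on $[g]$ and a set $B\subseteq[g]$, let
$$U(B)=\{u\notin B:\ j\to u\text{ for all }j\in B\}.$$
Choose a tournament such that, for all $|B|\le h$ and all $j\in[g]$,
$$|U(B)|\ge2^{-h-1}g,\qquad |\{u\in U(B):u\to j\}|\le(\tfrac12+\varepsilon)|U(B)|.\tag{2}$$
A random tournament works. For $j\in B$ the second set is empty. For $j\notin B$, the edges between $j$ and $U(B)$ are independent of the edges that determine $U(B)$. So each of the $O(g^{h+1})$ conditions fails with probability $\exp(-\Omega_\varepsilon(g))$.

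**Step 2: the family.** Label the main tracks by vectors in $\{0,1\}^g$, using each vector equally often. Let $T_u$ be the set of main tracks whose label has $u$th coordinate $1$. Take disjoint segments $S_1,\dots,S_g$.

On the auxiliary tracks place disjoint copies $\mathcal G_1,\dots,\mathcal G_g$ of an intersecting separated family with $\tau\ge\varepsilon^2m^2/12$. Such a family exists by Section 2.

A member of $\mathcal K$ of *type $u$* is any subset of the grid that meets every main track and contains

- a member of $\mathcal G_u$,
- a post in $T_u\times S_u$, and
- a sweep in $T_j\times S_j$ for every $j$ with $u\to j$.

Two members of type $u$ meet because $\mathcal G_u$ is intersecting. If $u\to j$, members of types $u$ and $j$ meet in $T_j\times S_j$. So $\mathcal K$ is intersecting.

**Step 3: choosing a type.** Fix $X$, and put $k_{jt}=|X\cap(\{t\}\times S_j)|$ for each main track $t$. Call $j$ *heavy* if $\sum_tk_{jt}>\gamma m^2$. The set $B$ of heavy indices has size at most $h$. Let $U=U(B)$. No vertex of $U$ has a heavy out-neighbor.

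Call a main track $t$ *typical* if, for every $j$,
$$|\{u\in U:\ u\to j,\ t\notin T_u\}|\le(\tfrac14+\varepsilon)|U|.$$
For a uniformly random track $t$, the events $t\notin T_u$ are independent and have probability $1/2$. By (2) and Hoeffding's inequality, the fraction of tracks that are not typical is at most $g\exp(-\varepsilon^2|U|/2)$. This is at most $\varepsilon$, since $g$ is large.

Let $A_u$ be the set of typical tracks outside $T_u$. By the definition of typical,
$$\sum_{u\in U}\ \sum_{j:\,u\to j}\ \sum_{t\in A_u}k_{jt}\le(\tfrac14+\varepsilon)|U|\,|X|.$$
The set $X$ pierces at most $24/\varepsilon^2\le\varepsilon|U|$ of the families $\mathcal G_u$. Averaging over the remaining vertices of $U$, we find $u$ such that $\mathcal G_u$ has an $X$-free member and
$$\sum_{j:\,u\to j}L_j\le(\tfrac14+2\varepsilon)\rho m^2,\qquad\text{where } L_j=\sum_{t\in A_u}k_{jt}.\tag{3}$$
Fix this $u$ and write $A=A_u$. We have $|A|\ge(\frac12-\varepsilon)m$, and $|A\cap T_j|\ge(\frac14-\varepsilon)m$ for $j\ne u$.

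Let $J$ be an inclusion-maximal set of out-neighbors of $u$ with
$$\sum_{j\in J}L_j\le(\tfrac18-4\varepsilon)m^2.\tag{4}$$
If $\rho\le\frac12-20\varepsilon$, then (3) shows that $J$ contains all out-neighbors of $u$.

**Step 4: sweeping the segments indexed by $J$.** Put $k_t=\sum_{j\in J}k_{jt}$. Define $x\in\mathbb R^m$ by $x_t=1/(k_t+\varepsilon m)$ for $t\in A$, and $x_t=0$ otherwise. By Cauchy–Schwarz and (4),
$$Z:=\sum_tx_t\ge\frac{|A|^2}{\sum_{t\in A}(k_t+\varepsilon m)}\ge\frac{1/4-\varepsilon}{1/8-3\varepsilon}\ge2+40\varepsilon.$$

Let $\chi_j\in\mathbb R^m$ be $1$ on $T_j$ and $-1$ elsewhere. These vectors are orthogonal and have squared norm $m$, so
$$\sum_j\langle x,\chi_j\rangle^2\le m\|x\|^2\le\varepsilon^{-2}.$$
Call $j\in J$ *exceptional* if $\langle x,\chi_j\rangle<-\varepsilon$. At most $\varepsilon^{-4}$ indices are exceptional.

If $j\in J$ is not exceptional, then
$$Z_j:=\sum_{t\in T_j}x_t=\tfrac12\big(Z+\langle x,\chi_j\rangle\big)\ge1+19\varepsilon.$$
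In this case set $p_{jt}=x_t/Z_j$ for $t\in T_j$, and $p_{jt}=0$ otherwise.

If $j$ is exceptional, let $(p_{jt})_t$ be the probability vector on $T_j\setminus T_u$ proportional to $1/(k_{jt}+\gamma m)$. There are $m/4$ such tracks and $j$ is not heavy, so
$$\sum_{t\in T_j\setminus T_u}\frac1{k_{jt}+\gamma m}\ge\frac{(m/4)^2}{\gamma m^2+\gamma m^2/4}=\frac1{20\gamma}.$$
Thus $p_{jt}\le20/m$ and $p_{jt}k_{jt}\le20\gamma$.

In both cases $(p_{jt})_t$ is a probability vector supported on $T_j\setminus T_u$, with entries at most $1/(\varepsilon m)$. For every $t$,
$$\sum_{j\in J}p_{jt}k_{jt}\le\frac{x_tk_t}{1+19\varepsilon}+20\gamma\varepsilon^{-4}\le\frac1{1+19\varepsilon}+\varepsilon\le1-\varepsilon.$$
Lemma 6 now gives $X$-free sweeps in $T_j\times S_j$ for all $j\in J$. Together they use at most one run per track and no track of $T_u$.

Add an $X$-free post in $T_u\times S_u$ and an $X$-free member of $\mathcal G_u$. Then add one $X$-free point on each main track that is still unused. The resulting set has at most one run per track. If $J$ contains all out-neighbors of $u$, this set belongs to $\mathcal K$ and we are done. In particular, (i) holds.

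**Step 5: the remaining segments.** Suppose that some out-neighbors of $u$ lie outside $J$. None of them is heavy, so by maximality the sum in (4) exceeds $(\frac18-4\varepsilon-\gamma)m^2$. By (3), the numbers $L_j$ of the remaining out-neighbors sum to at most $(\frac\rho4-\frac18+9\varepsilon)m^2$.

For each remaining $j$, choose $t\in A\cap T_j$ with $k_{jt}$ smallest, and add the sweep $(\{t\}\times S_j)\setminus X$. It has at most $1+L_j/((\frac14-\varepsilon)m)$ runs. In total this adds at most $g+(\rho-\frac12+O(\varepsilon))m$ runs to the at most $m+\lceil\varepsilon m\rceil$ already present. Since $m$ is large, (ii) follows. ∎

### The bound $s(d)\ge(1/2-o(1))d^2$

Keep the members of $\mathcal K$ that have at most one run per track. By (i),
$$s(m+\lceil\varepsilon m\rceil)>(\tfrac12-20\varepsilon)m^2$$
for all large multiples $m$ of $2^g$. The function $s$ is nondecreasing and $\varepsilon$ is arbitrary, so the bound follows. ∎

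### The bound $f(d)\ge(2/3-o(1))d^2$

Replace every point of the grid of Proposition 7 by a *cell* of $w$ consecutive points. Members of $\mathcal K$ become unions of whole cells, with the same numbers of runs. Take three disjoint copies of this refined grid, indexed by $\mathbb Z_3$, and lay all their tracks on one line.

A set of *type $i$* is the union of

- a member of $\mathcal K$ in copy $i$, and
- one main track of copy $i+1$ with fewer than $w$ points deleted.

Two sets of type $i$ meet in copy $i$. Sets of types $i$ and $i+1$ meet in copy $i+1$, because the latter contains a whole cell of every main track there. So the family is intersecting.

Let $|X|\le\frac32m^2$. Suppose $X$ has $r_im^2/2$ points in copy $i$, so that $r_0+r_1+r_2\le3$. In copy $i$, apply (ii) to the set of cells that meet $X$. In copy $i+1$, use the main track with the fewest points of $X$. This gives an $X$-free set of type $i$ with at most
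$$\tfrac m2\big(1+\max\{1,r_i\}+r_{i+1}+O(\varepsilon)\big)$$
runs.

We claim that $\max\{1,r_i\}+r_{i+1}\le2$ for some $i$. Suppose not. Whenever $r_{i+1}\le1$, we then have $r_i>2-r_{i+1}\ge1$. So the pairs $\{i,i+1\}$ with $r_{i+1}\le1$ are disjoint, and each has $r_i+r_{i+1}>2$. Every index outside these pairs has $r_i>1$. Hence $r_0+r_1+r_2>3$, a contradiction.

Therefore, for an absolute constant $C$, the sets with at most $(\frac32+C\varepsilon)m$ runs form an intersecting family with $\tau>\frac32m^2$. The function $f$ is nondecreasing and $\varepsilon$ is arbitrary, so $f(d)\ge(\frac23-o(1))d^2$. This completes the proof of Theorem 1. ∎

### Proof of Corollary 2

A preference is *hungry* if in every division it selects some tuple of pieces of positive length. It is *closed* if each tuple is selected on a closed set of divisions.

Put $k=\lceil dr/s(d)\rceil$. Take a separated family with $\nu=k$ and $\tau=k\,s(d)\ge dr$. We may assume that all endpoints are integers and that every member meets all $d$ lines. Enlarge every interval by $1/3$ at both ends. Rounding to the nearest integer shows that $\tau$ does not change.

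Let cake $t$ be an interval of line $t$ containing all the enlarged intervals on that line. Declare a tuple of closed pieces preferred if its union contains an enlarged member. This preference is closed. It is hungry because the $d(r-1)<\tau$ cut points miss some enlarged member.

Among any $k+1$ preferred tuples, two contain enlarged members that overlap in an interval of positive length. These two tuples share a piece. ∎

## 5. Proof of Theorem 3

We allow repeated members. This does not affect $H_d(p,q)$, since repeated members can be made distinct by small enlargements that do not change which subfamilies have a common point. Write $D=d^{1/(q-1)}$.

### Lower bound

Take $p-q$ distinct singletons and $q$ copies of one further singleton. This family shows that $H_d(p,q)\ge p-q+1$.

Next we construct a family with $\tau\ge dD/16$ in which any $q$ members have a common point. Put $x=(d/4)^{1/(q-1)}$, so that $x\ge D/4$.

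If $x<2$, then $D<8$. Take all sets obtained from a run of $qd$ points by deleting at most $d-1$ points. Any $q$ of them meet, and $\tau\ge d\ge dD/8$.

If $x\ge2$, choose a prime $r$ with $x/2\le r\le x$. In the projective space $\mathrm{PG}(q,r)$:

- any $q$ hyperplanes have a common point;
- each hyperplane has fewer than $2r^{q-1}\le d/2$ points;
- each point lies in less than a $1/r$ fraction of the hyperplanes.

Assign disjoint runs of $qd$ integers to the points of this space. A member is the union of the runs belonging to one hyperplane, with at most $d/2$ integers deleted. It has at most $d$ runs.

Any $q$ members meet, because they share a run from which at most $qd/2$ integers have been deleted in total. If $|X|\le rd/2$, then by averaging the runs of some hyperplane contain at most $d/2$ points of $X$. So some member is $X$-free, and $\tau>rd/2\ge dD/16$.

Now take $\lfloor(p-1)/(q-1)\rfloor\ge p/(2q)$ disjoint copies of this family, repeating members if needed to have at least $p$. Among any $p$ members, some $q$ lie in the same copy. Hence $H_d(p,q)\ge pdD/(32q)$.

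### Upper bound

We follow the linear programming approach of [Al], with an added cap on the weights. Let $\mathcal F$ have the $(p,q)$-property. Let $V$ be the maximum of $\sum_{F\in\mathcal F}y_F$ subject to
$$0\le y_F\le1/q,\qquad \sum_{F\ni x}y_F\le1\quad\text{for every point }x.$$

Take an optimal $y$ and put $\theta=1/(4eD)$. Sample each $F$ independently with probability $\theta qy_F$. Discard a sampled member if the left endpoint of one of its components lies in at least $q-1$ other sampled members. Given that $F$ is sampled, it is discarded with probability at most
$$d\,\frac{(\theta q)^{q-1}}{(q-1)!}\le d\,(2e\theta)^{q-1}\le\frac12.$$

Intervals with a common point all contain the largest of their left endpoints. So no $q$ retained members have a common point, and fewer than $p$ members are retained. Taking expectations gives $\theta qV/2\le p$, that is, $V\le8eDp/q$.

By duality there are a finitely supported measure $\mu$ and numbers $z_F\ge0$ with
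$$\mu(F)+z_F\ge1\quad\text{for all }F,\qquad \mu(\mathbb R)+\frac1q\sum_Fz_F=V.$$
At most $2\sum_Fz_F$ members have $z_F\ge1/2$, and we pierce these individually. Every other member has a component of measure greater than $1/(2d)$. At most $2d\mu(\mathbb R)$ such components are pairwise disjoint. Since $\tau=\nu$ for intervals, that many points pierce them all. Therefore
$$\tau(\mathcal F)\le2\max\{d,q\}\,V\le16e\max\{d,q\}\,\frac pq\,d^{1/(q-1)}.\tag{5}$$
For $q\le2d$ this is the required bound.

For $q>2d$, put
$$q'=\min\{q,\max\{2d,p-q\}\},\qquad p'=q'+p-q.$$
Then $\mathcal F$ has the $(p',q')$-property, as we see by adding $q-q'$ further members to any $p'$ given ones. We have $q'\ge2d$, so $d^{1/(q'-1)}\le2$. Applying (5) to $(p',q')$ gives
$$\tau(\mathcal F)\le32e\,p'\le64e\,(d+p-q).$$
Since $d\le pdD/q$, the proof is complete. ∎

## 6. Proof of Theorem 4

Put $k=d-1$. We use the standard decomposition of the complete graph on $\mathbb Z_{2k}$ into $k+1=d$ spanning star forests [AK]. Let $\Sigma_v$ be the star with center $v$ and leaves $v+1,\dots,v+k-1$. The first $k$ forests are $\Sigma_v\cup\Sigma_{v+k}$ for $0\le v<k$. The last forest consists of the edges $\{v,v+k\}$ for $0\le v<k$, with $v$ as center.

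Give each forest its own line, and give the stars of that forest disjoint intervals on the line. Create $n$ members for each vertex. For each star, all members belonging to its center take the whole interval of the star. The members belonging to its leaves take pairwise distinct single points of that interval.

Each member then has exactly one interval on each line, and no point is covered more than $n+1$ times. Members belonging to different vertices meet in the interval of the star containing the edge between those vertices. Members belonging to the same vertex $v$ meet in the interval of $\Sigma_v$. ∎

For example, $d=3$ and $n=4$ give $16$ pairwise intersecting separated $3$-intervals with $\Delta=5$. Here $\tau^*\ge16/5>3$, and $16>3\Delta$ matchings are needed.

## 7. What remains open

For large $d$, the ratio $s(d)/d^2$ lies between $1/2-o(1)$ and $1$, and $f(d)/d^2$ lies between $2/3-o(1)$ and $1$. It remains open whether either Tardos–Kaiser bound can be improved by a constant factor.

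## References

[AHZ] R. Aharoni, R. Holzman, S. Zerbib, *Edge-covers in d-interval hypergraphs*, arXiv:1605.01942.

[AKZ] R. Aharoni, T. Kaiser, S. Zerbib, *Fractional covers and matchings in families of weighted d-intervals*, Combinatorica 37 (2017); arXiv:1402.2064.

[AK] J. Akiyama, M. Kano, *Path factors of a graph*, in Graphs and Applications, Wiley, 1985.

[Al] N. Alon, *Piercing d-intervals*, Discrete Comput. Geom. 19 (1998), 333–334.

[DS] L. Dubins, E. Spanier, *How to cut a cake fairly*, Amer. Math. Monthly 68 (1961).

[EL] P. Erdős, L. Lovász, *Problems and results on 3-chromatic hypergraphs and some related questions*, in Infinite and Finite Sets, North-Holland, 1975.

[FZ] F. Frick, S. Zerbib, *Colorful coverings of polytopes and piercing numbers of colorful d-intervals*, Combinatorica 39 (2019).

[Ka] T. Kaiser, *Transversals of d-intervals*, Discrete Comput. Geom. 18 (1997).

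[KS] C. Keller, S. Smorodinsky, *New quantitative bounds for the (p,q)-theorem for unions of convex sets*, arXiv:2608.13176.

[Ma] J. Matoušek, *Lower bounds on the transversal numbers of d-intervals*, Discrete Comput. Geom. 26 (2001).

[Mc] D. McGinnis, *Matroid colorings of KKM covers*, arXiv preprint, 2024.

[MZ] D. McGinnis, S. Zerbib, *Using the KKM theorem*, arXiv:2408.03921.

[NSZ] K. Nyman, F. E. Su, S. Zerbib, *Fair division with multiple pieces*, arXiv:1710.09477.

[Pa] C. Pabbaraju, *Optimal unambiguous DNFs and Alon–Saks–Seymour*, arXiv:2608.02533.

[Sg] J. Sgall, *Solution of a covering problem related to labelled tournaments*, J. Graph Theory 23 (1996).

[Ta] G. Tardos, *Transversals of 2-intervals, a topological approach*, Combinatorica 15 (1995), 123–134.

[Ze] S. Zerbib, *The (p,q) property in families of d-intervals and d-trees*, arXiv:1703.02939.
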